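\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\kk}{\Bbbk}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rhu}{\rightharpoonup}
\newcommand{\To}{\longrightarrow}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Auslander theorem for arbitrary homological determinant]{Auslander theorem for Hopf actions with arbitrary homological determinant}
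\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every homogeneous inner faithful action of a semisimple Hopf algebra on a noetherian Artin-Schelter regular algebra, we prove that the Auslander map is injective, and that it is bijective exactly when the semi-invariants of the homological determinant have no common factor. We also prove that every noetherian Artin-Schelter regular algebra is a domain and a maximal order.
\end{abstract}

\maketitle

\section*{Introduction}

We work over a field $\kk$, which is arbitrary unless stated otherwise.

For a finite linear group $G$ acting on a polynomial ring $R$ in characteristic zero, Auslander's theorem identifies $R\#G$ with $\End_{R^G}(R)$ precisely when $G$ contains no reflection. In the noncommutative version, $R$ is a noetherian Artin-Schelter (AS) regular algebra, and $H$ is a semisimple Hopf algebra acting on $R$ homogeneously and inner faithfully. One asks when the \emph{Auslander map}
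$$\varphi: R\#H \To \End_{R^H}(R), \qquad r\#h \mapsto \big(x \mapsto r(h \rhu x)\big)$$
is bijective. Chan, Kirkman, Walton and Zhang conjectured that trivial homological determinant is sufficient \cite[Conjecture 0.2]{CKWZ}. Zhu proved this when $R$ satisfies a polynomial identity (PI) and $H$ is a group algebra or its dual \cite[Theorem 1.27]{Zhu}. Li and Zhu removed the restriction on $H$ \cite[Theorem 1.4]{LZ}, and Sciandra has now proved the conjecture.

\begin{thm}\cite[Theorem 1.1]{Sci}\label{Sciandra}
If the homological determinant is trivial, then $\varphi$ is bijective.
\end{thm}

This is the analogue of Auslander's theorem for subgroups of $\mathrm{SL}_n(\kk)$. For other actions, the known results need further hypotheses. If $R$ is Cohen-Macaulay (CM), then $\varphi$ is bijective if and only if the pertinency is at least two \cite[Theorem 0.3]{BHZ}. In characteristic zero, Li and Zhu showed that $\varphi$ is injective if $R$ is PI, and bijective if $R$ is CM and $H=\kk G$ for a group without quasi-reflections \cite[Corollaries 4.8 and 3.9]{LZ}. Crawford treated group actions and coactions in dimension two \cite{Cr1,Cr2}.

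Our main theorem is a necessary and sufficient condition with no such hypothesis. Let $t$ be the normalized integral of $H$, let $\delta:H\to\kk$ be the homological determinant, and put
$$R_\delta=\{r\in R \mid h\rhu r=\delta(h)r \text{ for all } h\in H\}.$$

\begin{thm}[Theorems \ref{domain} and \ref{main}]\label{A}
Let $R$ be a noetherian AS regular algebra, and let $H$ be a semisimple Hopf algebra acting on $R$ homogeneously and inner faithfully. Then $R$ is a domain, $R\#H$ is prime, and $\varphi$ is injective. Moreover, the following are equivalent.
\begin{enumerate}
\item $\varphi$ is bijective.
\item The map $\widetilde t:R\to\Hom_{R^H}(R,R^H)$, $\widetilde t(r)(x)=t\rhu(rx)$, is bijective.
\item $R_\delta$ has no common right factor, in the following sense: if $q$ lies in the quotient division ring of $R$ and $R_\delta\, q\subseteq R$, then $q\in R$.
\end{enumerate}
\end{thm}

Theorem \ref{Sciandra} is the case $1\in R_\delta$. We start from Sciandra's splitting argument, which we apply to arbitrary ideals of a noetherian twisted Calabi-Yau algebra. It shows that such an algebra is a product of prime rings (Theorem \ref{prime}). Over an algebraically closed field of characteristic zero, injectivity and the equivalence of (1) and (2) also hold for ungraded actions on noetherian twisted Calabi-Yau domains (Theorem \ref{ungraded}). To prove this we answer a question of Cuadra, Etingof and Walton \cite[Question 3.5]{CEW}.

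In Section 2 we strengthen the conclusion of Theorem \ref{Sciandra}.

\begin{thm}[Theorem \ref{max}]\label{B}
Let $R$ and $H$ be as in Theorem \ref{A}. If $\delta$ is trivial, then $R\#H$ and $R^H$ are maximal orders. In particular, every noetherian AS regular algebra is a maximal order.
\end{thm}

Noetherian AS regular algebras were known to be domains in low dimension \cite{ATV} and in the Auslander regular case \cite{Lev}. They were known to be maximal orders in the Auslander regular CM case \cite{St}, which includes the PI case \cite{SZ}. We know of no earlier proof of either property in general.

Finally, we determine what the absence of quasi-reflections amounts to.

\begin{thm}[Theorem \ref{refl}]\label{C}
Let $\kk$ be algebraically closed of characteristic zero, let $R$ be a noetherian AS regular CM algebra, and let $G$ be a finite group of graded automorphisms of $R$. Then $G$ contains no quasi-reflection if and only if $\varphi$ is bijective and $R^G$ is a maximal order.
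\end{thm}

Together with Theorem \ref{B}, this proves a conjecture of Li and Zhu \cite[Conjecture 1.3]{LZ}. We have not been able to decide whether the CM hypothesis, or the condition on $R^G$, can be dropped from Theorem \ref{C}.

\section{The Auslander theorem}

Modules are right modules unless stated otherwise, and left $B$-modules are regarded as $B^{\op}$-modules. Noetherian means left and right noetherian. The \emph{grade} of a left or right $B$-module $M$ is $j_B(M)=\inf\{i\mid \Ext^i(M,B)\neq0\}$.

\subsection{Twisted Calabi-Yau algebras}

\begin{defn}
An algebra $B$ is \emph{twisted Calabi-Yau} of dimension $d$, with \emph{Nakayama automorphism} $\mu$, if it has a bounded resolution by finitely generated projective bimodules, and $\Ext^i_{B^e}(B,B\otimes B)$ is zero for $i\neq d$ and is isomorphic to $U={}^1B^{\mu}$ for $i=d$.
\end{defn}

Here $\Ext$ is computed with the outer bimodule structure of $B\otimes B$, and it is a bimodule through the inner one. Such an algebra has finite global dimension. In this subsection and the next, $B$ is a noetherian twisted Calabi-Yau algebra, not necessarily graded.

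The first lemma is a form of the left-right symmetry of rigid dualizing complexes (compare \cite{YZ}).

\begin{lem}\label{duals}
Let $M$ be a $B$-bimodule which is finitely generated on each side. Then, in the derived category of bimodules,
$$\RHom_B(M,B)\otimes_BU\cong U\otimes_B\RHom_{B^{\op}}(M,B).$$
\end{lem}
\begin{proof}
Let $K\to B$ be a bounded resolution by finitely generated projective bimodules, so that $K^\vee=\Hom_{B^e}(K,B\otimes B)\simeq U[-d]$. Let $F\to M$ be a projective bimodule resolution, and put $X=\Hom_B(F,B)$. As a complex of right modules, $F$ is homotopy equivalent to a complex of finitely generated projectives. Hence $B\otimes X\to\Hom_B(F,B\otimes B)$ is a quasi-isomorphism. We obtain a quasi-isomorphism
\begin{align*}
X\otimes_BK^\vee\cong\Hom_{B^e}(K,B\otimes X)&\To\Hom_{B^e}(K,\Hom_B(F,B\otimes B))\\
&\ \cong\ \Hom_{B^e}(K\otimes_BF,B\otimes B)
\end{align*}
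which respects the inner actions. Thus $\RHom_B(M,B)\otimes_BU$ is isomorphic to $\RHom_{B^e}(M,B\otimes B)[d]$. The same argument with $F\otimes_BK$ shows that $U\otimes_B\RHom_{B^{\op}}(M,B)$ is isomorphic to this object too.
\end{proof}

For graded $\mu$-stable ideals, part (2) below is Sciandra's \cite[Theorem 3.6]{Sci}. The factorization in the proof is his \cite[Lemma 3.1]{Sci}, with Lemma \ref{duals} in place of local cohomology.

\begin{lem}\label{split}
Let $I$ be an ideal of $B$, and let $i\geq0$.
\begin{enumerate}
\item The bimodule $\Ext^i_B(B/I,B)$ is finitely generated on each side, and $\mu(I)$ annihilates it on the left.
\item The map $\Ext^i_B(B/I,B)\to\Ext^i_B(B/I,B/\mu(I))$ is a split monomorphism of left modules.
\end{enumerate}
The same holds with left and right exchanged and $\mu$ replaced by $\mu^{-1}$.
\end{lem}
\begin{proof}
The module $\Ext^i_B(B/I,B)$ is finitely generated on the left, and $\Ext^i_{B^{\op}}(B/I,B)$ is finitely generated on the right. By Lemma \ref{duals} they differ by a twist, which gives the finiteness in (1).

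Let $N$ be an injective bimodule resolution of $B$. The ideal $I$ annihilates every term of $\Hom_{B^{\op}}(B/I,N)$ on the left. Since $\mu(I)U=UI$, the ideal $\mu(I)$ annihilates every term of
$$C=U\otimes_B\Hom_{B^{\op}}(B/I,N)\otimes_BU^{-1}.$$
By Lemma \ref{duals}, $C\cong\RHom_B(B/I,B)$. This proves (1).

Let $F\to B/I$ be a bounded resolution by finitely generated projective right modules. Then $X=\Hom_B(F,B)$ is a bounded complex of projective left modules, so there is a quasi-isomorphism $X\to C$ of complexes of left modules. It factors through $X/\mu(I)X=\Hom_B(F,B/\mu(I))$. Taking cohomology gives (2).
\end{proof}

\begin{thm}\label{prime}
A noetherian twisted Calabi-Yau algebra is a finite direct product of prime rings.
\end{thm}
\begin{proof}
For an ideal $I$, identify $\Hom_B(B/I,B)$ with the ideal $\ell(I)=\{b\mid bI=0\}$. If $\mu(I)=I$, then $\ell(I)\to B/I$ is split injective by Lemma \ref{split}(2), so $\ell(I)\cap I=0$. Apply this to the nilpotent radical $I$. If it were nonzero, its last nonzero power would lie in $\ell(I)\cap I$. Hence $B$ is semiprime.

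Let $P$ be a minimal prime. Then $\ell(P)$ contains the intersection of the other minimal primes, so $\ell(P)\not\subseteq P$. Lemma \ref{split}(1) gives $\mu(P)\ell(P)=0$. Thus $\mu(P)\subseteq P$, and $\mu(P)=P$ by minimality. The image $L$ of $\ell(P)$ in $B/P$ is therefore a nonzero ideal with a complementary left ideal $L'$. As $LL'\subseteq L\cap L'=0$ and $B/P$ is prime, $L'=0$. So $B=\ell(P)\oplus P$ for each minimal prime $P$, and the theorem follows.
\end{proof}

\subsection{The Auslander map of an idempotent}

Assume now that $B$ is prime. Let $Q$ be its simple artinian quotient ring, and extend $\mu$ to $Q$. For a nonzero ideal $I$, put
$$I^*=\{q\in Q\mid qI\subseteq B\}.$$
Since $I$ contains a regular element, $\Hom_B(I,B)=I^*$ and $\Ext^1_B(B/I,B)=I^*/B$. By the ascending chain condition, an ideal $I$ which is comparable with $\mu(I)$ is equal to $\mu(I)$.

\begin{lem}\label{key}
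Let $I$ be a nonzero ideal of $B$, and let $q\in Q$.
\begin{enumerate}
\item $qI\subseteq B$ if and only if $\mu(I)q\subseteq B$. Hence $Iq\subseteq B$ if and only if $q\in\mu^{-1}(I^*)$.
\item If $qI\subseteq\mu(I)$ or $\mu(I)q\subseteq I$, then $q\in B$.
\item Let $E$ be a subring of $Q$ with $B\subseteq E\subseteq I^*$. If $\mu(E)\subseteq E$ or $\mu^{-1}(E)\subseteq E$, then $E=B$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is Lemma \ref{split}(1) with $i=1$, applied to $I$ on one side and to $\mu(I)$ on the other.

(2) If $qI\subseteq\mu(I)$, then $q$ induces the zero map $I\to B/\mu(I)$. So its class in $I^*/B$ maps to zero in $\Ext^1_B(B/I,B/\mu(I))$, and $q\in B$ by Lemma \ref{split}(2). The other case is symmetric.

(3) The ideal $\fc=\{b\in B\mid Eb\subseteq B\}$ contains $I$, and $E\fc\subseteq\fc$ because $E$ is a ring. The hypothesis makes $\fc$ and $\mu(\fc)$ comparable, hence equal. Now (2) gives $E\subseteq B$.
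\end{proof}

Let $e\in B$ be a nonzero idempotent and $A=eBe$. Left multiplication defines maps
$$\varphi:B\To\End_A(Be),\qquad \nu:eB\To\Hom_A(Be,A).$$
For Auslander Gorenstein rings, Zhu characterized the bijectivity of $\varphi$ by three conditions, one of which is the bijectivity of $\nu$ \cite[Theorem 1.7]{Zhu}. In our setting this one condition suffices.

\begin{thm}\label{idem}
Let $B$ be a prime noetherian twisted Calabi-Yau algebra, let $e$ be a nonzero idempotent, and let $e'$ be either $\mu(e)$ or $\mu^{-1}(e)$. Then $\varphi$ is injective, and the following are equivalent.
\begin{enumerate}
\item $\varphi$ is bijective.
\item $\nu$ is bijective.
\item The left module $Be/Be'Be$ has grade at least two.
\end{enumerate}
\end{thm}
\begin{proof}
Put $J=BeB$ and $E=J^*$. Since $J^2=J$, we have $E=\{q\mid qJ\subseteq J\}$, so $E$ is a ring. The kernel of $Be\otimes_AeB\to J$ is annihilated by $J$, so it has no nonzero map to $B$. Hence, as in \cite{Buc},
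\begin{equation}\label{End}
\End_A(Be)\cong\Hom_B(Be\otimes_AeB,B)=\Hom_B(J,B)=E,
\end{equation}
and $\varphi$ is the inclusion $B\subseteq E$.

Write $e'=\mu^{\epsilon}(e)$ with $\epsilon=\pm1$. We have $\Hom_{B^{\op}}(B/Be'B,B)=0$, and Lemma \ref{key}(1) gives $\Ext^1_{B^{\op}}(B/Be'B,B)=\mu^{\epsilon-1}(E)/B$. Passing to the summand $Be/Be'Be$, we see that (3) is equivalent to
\begin{equation}\label{eps}
e\,\mu^{\epsilon-1}(E)\subseteq B.
\end{equation}
This holds if $E=B$. Conversely, \eqref{eps} gives $J\mu^{\epsilon-1}(E)\subseteq B$. By Lemma \ref{key}(1), $\mu^{\epsilon-1}(E)\subseteq\mu^{-1}(E)$, that is, $\mu^\epsilon(E)\subseteq E$. So $E=B$ by Lemma \ref{key}(3). Thus (1) and (3) are equivalent for either sign.

Finally, \eqref{End} identifies $\Hom_A(Be,A)$ with $eE$, and $\nu$ with the inclusion $eB\subseteq eE$. So (2) is \eqref{eps} with $\epsilon=1$.
\end{proof}

\subsection{Auslander theorem for AS regular algebras}

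A noetherian connected graded algebra $R$ is \emph{AS regular} if it has finite global dimension $d$ and finite Gelfand-Kirillov dimension, and if on both sides $\Ext^i(\kk,R)$ is zero for $i\neq d$ and one-dimensional for $i=d$. Such an algebra is twisted Calabi-Yau \cite[Lemma 1.2]{RRZ}.

\begin{thm}\label{domain}
Every noetherian AS regular algebra $R$ is a domain.
\end{thm}
\begin{proof}
A connected graded algebra has no nontrivial idempotent, so $R$ is prime by Theorem \ref{prime}. We finish with the rank argument of Walker \cite{Wal}. Let $\rho(M)$ be the length of $M\otimes_RQ$, where $Q$ is the quotient ring of $R$. A finitely generated graded module $M$ has a finite free resolution, so $\rho(R)$ divides $\rho(M)$. If $a\neq0$ is homogeneous, then $0<\rho(aR)\leq\rho(R)$, and hence $\rho(aR)=\rho(R)$. The right annihilator of $a$ is then a right ideal of rank zero, so it is zero. Taking leading terms shows that $R$ is a domain.
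\end{proof}

Let $H$ be a semisimple Hopf algebra, with integral $t$ such that $\varepsilon(t)=1$. An action of $H$ on an algebra $R$ is \emph{inner faithful} if no nonzero Hopf ideal annihilates $R$. Put $B=R\#H$ and $e=1\#t$. Then $eBe\cong R^H$ and $Be\cong R$, and $\varphi$ is the Auslander map of the introduction. The map $\nu$ is bijective if and only if $\widetilde t$ is \cite[Lemma 1.9]{Zhu}. For noetherian $R$, we have $j_B=j_R$ on finitely generated $B$-modules, since $R\subseteq B$ is a Frobenius extension (see \cite[Lemma 1.26]{Zhu}).

The next lemma follows the idea of \cite[Section 4.1]{LZ}.

\begin{lem}\label{central}
If the action is inner faithful, then $0$ and $1$ are the only central idempotents of $R\#H$ which lie in $H$.
\end{lem}
\begin{proof}
Let $f$ be such an idempotent. Replacing $f$ by $1-f$, we may assume $\varepsilon(f)=1$. If $f$ acts as the identity on a left $H$-module $V$, then by centrality it does so on $B\otimes_HV\cong R\otimes V$. Thus $1-f$ annihilates $R^{\otimes i}$ for all $i\geq0$. The common annihilator of these modules is a Hopf ideal \cite{PQ}, so it is zero.
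\end{proof}

We refer to \cite[Definition 3.3]{KKZ} for the homological determinant $\delta$. We use it only through the following result.

\begin{lem}\cite[Theorems 0.2 and 4.1]{RRZ}\label{Nak}
Let a semisimple Hopf algebra $H$ act homogeneously on a noetherian AS regular algebra $R$. Then $R\#H$ is twisted Calabi-Yau. It has a graded Nakayama automorphism $\mu$ whose restriction to $H$ is $\mu_H\circ\Xi$, where $\mu_H$ is a Nakayama automorphism of $H$ and $\Xi(h)=\sum\delta(h_1)h_2$.
\end{lem}

A semisimple algebra is symmetric, so $\mu_H$ is inner.

\begin{thm}\label{main}
Let $R$ be a noetherian AS regular algebra, and let $H$ be a semisimple Hopf algebra acting on $R$ homogeneously and inner faithfully. Then $R\#H$ is prime, $\varphi$ is injective, and conditions (1), (2) and (3) of Theorem \ref{A} are equivalent. One may replace $\delta$ by its convolution inverse in (3).
\end{thm}
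\begin{proof}
The algebra $B=R\#H$ is noetherian and twisted Calabi-Yau. Central idempotents of an $\mathbb N$-graded ring have degree zero, and $B_0=H$. So $B$ is prime by Lemma \ref{central} and Theorem \ref{prime}, and Theorem \ref{idem} applies. It remains to interpret its third condition.

For a character $\chi$ of $H$, let $e_\chi\in H$ be the corresponding primitive central idempotent. Since $\chi\circ\Xi=\delta*\chi$ and $\mu_H$ is inner, we have $\mu^{-1}(e)=e_\delta$ and $\mu(e)=e_{\delta^{-1}}$. Take $\chi=\delta^{\pm1}$. The isomorphism $Be\cong R$ carries $e_\chi Be$ to $R_\chi$, which is nonzero because $B$ is prime. It carries $Be_\chi Be$ to $RR_\chi$. So the third condition says that $j_R(R/RR_\chi)\geq2$. As $R$ is a noetherian domain, we have $\Hom_{R^{\op}}(R/RR_\chi,R)=0$ and
$$\Ext^1_{R^{\op}}(R/RR_\chi,R)=\{q\mid R_\chi\, q\subseteq R\}/R,$$
where $q$ runs over the quotient division ring of $R$. This is condition (3).
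\end{proof}

\begin{ex}
For $H=(\kk G)^*$, the action is a $G$-grading and $R_\delta$ is a single component. Take $R=\kk\langle x,y\rangle/(x^2-y^2)$, where the $G$-degrees $g,h$ of $x,y$ generate $G$ and satisfy $g^2=h^2$. The component to be tested has degree $g^2$, which is central in $G$. The element $x^2$ is central in $R$, and the alternating words in $x,y$ form a basis of $R/(x^2)$.

If $g^2\notin\langle gh\rangle$, then no alternating word has degree $g^2$, so $x^2$ is a common factor. If $g^2=(gh)^i$, then the component contains $x^2$, $(xy)^i$ and $(yx)^i$, which generate a left ideal of finite codimension. Hence $\varphi$ is bijective if and only if $g^2\in\langle gh\rangle$. Compare \cite{Cr2}.
\end{ex}

\subsection{Ungraded actions}

In this subsection $\kk$ is algebraically closed of characteristic zero. Then $H^*$ is semisimple and $S^2=\mathrm{id}$, by the theorems of Larson and Radford (see \cite{Mon}). Without a grading, we need another way to locate the central idempotents. The next result answers \cite[Question 3.5]{CEW}. For group algebras it is due to Cuadra and Etingof \cite[Theorem 3.1]{CE}.

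\begin{prop}\label{Galois}
Let a semisimple Hopf algebra $H$ act inner faithfully on a division algebra $D$. Then $D\#H$ is simple. Equivalently, by \cite[Theorem 8.3.7]{Mon}, the extension $D^H\subseteq D$ is Hopf Galois.
\end{prop}
\begin{proof}
The ring $D\#H$ is semisimple artinian by Maschke's theorem. By Lemma \ref{central}, it suffices to show that its central idempotents lie in $H$.

Let $Z$ be the center of $D$, and let $\Lambda$ be the centralizer of $D$ in $D\#H$. Elements of $\Lambda$ which are independent over $Z$ are independent over $D$, so $\Lambda$ is a finite dimensional $Z$-algebra. It is stable under the $Z$-linear action $f\rhu(d\#h)=\sum d\#h_1f(h_2)$ of $H^*$. Letting $\Lambda$ act on $1\in D$ gives an antihomomorphism $\pi:\Lambda\to D$, and
\begin{equation}\label{coef}
\pi\Big(f\rhu\sum d_i\#h_i\Big)=\sum f(h_i)d_i .
\end{equation}

Let $\tau(a)\in Z$ be the trace of the left multiplication $L_a$ on $\Lambda$. As in \cite{Lin}, the identities $L_{f\rhu a}=\sum f_1L_aS(f_2)$ and $S^2=\mathrm{id}$ give $\tau(f\rhu a)=\varepsilon(f)\tau(a)$. So the kernel of the form $\tau(ab)$, which is the radical of $\Lambda$, is $H^*$-stable. It is nilpotent, so $\pi$ kills it, and it is zero by \eqref{coef}. Choose dual bases $x_i,y_i$ for this form. Then $\sum x_i\otimes y_i\in\Lambda\otimes_Z\Lambda$ is $H^*$-invariant, and
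$$\sum x_iy_i=1,\qquad \sum ax_i\otimes y_i=\sum x_i\otimes y_ia\quad(a\in\Lambda).$$

Let $\partial$ be a $\kk$-derivation of $Z$. Write $\Lambda\cong V\otimes_\kk Z$ for an $H^*$-module $V$, and put $\nabla=\mathrm{id}\otimes\partial$. Then $\gamma(a,b)=\nabla(ab)-\nabla(a)b-a\nabla(b)$ is a $Z$-bilinear, $H^*$-equivariant Hochschild cocycle. Put $\beta(a)=\sum x_i\gamma(y_i,a)$. Multiplying the cocycle identity for $(y_i,a,b)$ by $x_i$ and summing, we get
$$\gamma(a,b)=a\beta(b)+\beta(a)b-\beta(ab).$$
Hence $\theta_\partial=\nabla+\beta$ is an $H^*$-linear derivation of $\Lambda$ extending $\partial$.

Let $\Lambda_0$ be the common kernel of all the $\theta_\partial$. It is an $H^*$-stable $\kk$-subalgebra which contains the central idempotents of $D\#H$. The elements of $Z$ killed by every $\partial$ are those of $\kk$. Applying the $\theta_\partial$ to a shortest relation with one coefficient equal to $1$, we see that $\kk$-independent elements of $\Lambda_0$ are $Z$-independent. So $\pi(\Lambda_0)$ is a finite dimensional $\kk$-subalgebra of $D$, and therefore equals $\kk$. Now \eqref{coef} gives $\Lambda_0\subseteq H$.
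\end{proof}

\begin{thm}\label{ungraded}
Let $R$ be a noetherian twisted Calabi-Yau domain, and let $H$ be a semisimple Hopf algebra acting on $R$ inner faithfully. Then $\varphi$ is injective, and it is bijective if and only if $\widetilde t$ is bijective.
\end{thm}
\begin{proof}
The smash product of a twisted Calabi-Yau algebra with a semisimple Hopf algebra is twisted Calabi-Yau \cite{LM}. The action extends to the quotient division ring $D$ of $R$ \cite[Theorem 2.2]{SVO}, and a central idempotent of $R\#H$ remains central in $D\#H$. So $R\#H$ is prime by Proposition \ref{Galois} and Theorem \ref{prime}. Apply Theorem \ref{idem}.
\end{proof}

\section{Applications to maximal orders and quasi-reflections}

In this section $R$ and $H$ are as in Theorem \ref{main}, $B=R\#H$, and $\mu$ is as in Lemma \ref{Nak}. We write $h_M(z)$ for the Hilbert series of $M$, and all limits of series are taken as $z\to1^-$.

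We use two standard facts. If $M\neq0$ is a finitely generated graded $B$-module, then $h_M\in\mathbb Z[z^{\pm1}]\,h_R$ is rational, and $\GKdim M$ is the order of its pole at $z=1$ \cite[Corollary 2.2]{StZ}. If $Y$ is a prime noetherian algebra of finite GK dimension $s$, then its nonzero right ideals have dimension $s$, and its proper factor rings have dimension at most $s-1$ \cite{KL}.

\subsection{Maximal orders}

For a nonzero ideal $I$ of a prime noetherian ring with quotient ring $Q$, put $O_l(I)=\{q\in Q\mid qI\subseteq I\}$ and $O_r(I)=\{q\in Q\mid Iq\subseteq I\}$. The ring is a maximal order if and only if it equals $O_l(I)$ and $O_r(I)$ for every such $I$ \cite[5.1.4]{MR}.

\begin{lem}\label{corner}
$B$ is a maximal order if and only if $\varphi$ is bijective and $A=eBe$ is a maximal order.
\end{lem}
\begin{proof}
The quotient ring of $A$ is $eQe$. Put $J=BeB$. We treat $O_l$, the argument for $O_r$ being similar.

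Let $B$ be a maximal order. Then $J^*=O_l(J)=B$, so $\varphi$ is bijective by \eqref{End}. If $I$ is a nonzero ideal of $A$ and $q\in eQe$ satisfies $qI\subseteq I$, then $qBIB\subseteq BIB$. So $q\in B\cap eQe=A$.

Conversely, let $I$ be a nonzero ideal of $B$ and $E=O_l(I)$. Then $eEe\subseteq O_l(eIe)=A$, so $JEJ\subseteq B$. Hence $JE\subseteq J^*=B$, and $E\subseteq\mu^{-1}(J^*)=B$ by Lemma \ref{key}(1).
\end{proof}

\begin{lem}\label{local}
Let $P$ be a nonzero prime ideal of $B$ with $P^*\neq B$, and put $\fa=B\cap PP^*$.
\begin{enumerate}
\item $\fa\supsetneq P$, and $\Ext^i_B(B/P,M)\fa=0$ for all modules $M$ and all $i\geq2$.
\item If $\mu(P)\neq P$, then $P^*P\subseteq P$ and $\Ext^1_B(B/P,B/P)\fa=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $\fa=P$. By Lemma \ref{key}(1), $\mu(P)PP^*\subseteq B\cap PP^*=P$. Lemma \ref{key}(2) gives $PP^*\subseteq B$, so $PP^*=P$. The ring $E$ generated by $P^*$ then satisfies $PE=P$. Hence $E\subseteq\mu^{-1}(P^*)\subseteq\mu^{-1}(E)$. Lemma \ref{key}(3), applied to the ideal $\mu^{-1}(P)$, gives $E=B$, a contradiction.

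If $a=\sum p_jq_j\in\fa$ with $p_j\in P$ and $q_j\in P^*$, then left multiplication by $a$ on $P$ factors through a free module by way of $x\mapsto(q_jx)_j$. So $a$ annihilates $\Ext^{i-1}_B(P,M)=\Ext^i_B(B/P,M)$ for $i\geq2$.

(2) The ideal $P^*P$ satisfies $\mu(P)P^*P\subseteq P$, and $\mu(P)\not\subseteq P$. So $P^*P\subseteq P$, and $\fa P\subseteq P^2$. Thus $\fa$ annihilates $\Hom_B(P,B/P)$ and its quotient $\Ext^1_B(B/P,B/P)$.
\end{proof}

\begin{prop}\label{stable}
$B$ is a maximal order if and only if $\mu(P)=P$ for every nonzero graded prime $P$ with $P^*\neq B$.
\end{prop}
\begin{proof}
Necessity follows from Lemma \ref{local}(2). The condition is left-right symmetric by Lemma \ref{key}(1), so for sufficiency we need only show that $O_l(I)=B$ for all nonzero ideals $I$.

Suppose that this fails for a graded ideal, and choose a maximal such graded ideal $I$. Then $I^*\neq B$. Choose a graded ideal $P\supseteq I$ maximal with $P^*\neq B$. If $I_1^*=I_2^*=B$, then $(I_1I_2)^*=B$. Hence $P$ is prime, so $\mu(P)=P$ and $PP^*\subseteq B$. Now $IP^*$ is a graded ideal containing $I$, and $O_l(IP^*)\supseteq O_l(I)$. Therefore $IP^*=I$. The ring $E$ generated by $P^*$ is $\mu$-stable and satisfies $IE=I$, so $E\subseteq\mu^{-1}(I)^*$. Lemma \ref{key}(3) gives $E=B$, a contradiction.

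Now let $I$ be any nonzero ideal, and let $0\neq q\in O_l(I)$. Filter $B$ by the spaces $B_{\leq i}$, and let $\gr I\subseteq B$ be the ideal of leading forms of $I$. As $\gr I$ is finitely generated, there is a least integer $m$ such that $\deg(qx)\leq\deg x+m$ for all $x\in I$. Then $q$ induces a nonzero endomorphism of degree $m$ of the right module $\gr I$. By the graded case, it is left multiplication by some $b\in B_m$. So $m\geq0$, and $q-b$ is either zero or has a smaller value of $m$. By induction, $q\in B$.
\end{proof}

A prime which violates this condition can be detected by Hilbert series.

\begin{lem}\label{Euler}
Let $P$ be a nonzero graded prime with $P^*\neq B$ and $\mu(P)\neq P$. Put $Y=B/P$, $Y'=B/\mu(P)$ and $s=\GKdim Y$. Then there is an idempotent $f\in H$ such that $(1-z)^s(h_{Yf}-h_{Y'f})$ does not tend to zero.
\end{lem}
\begin{proof}
Let $M$ be a finitely generated graded $B$-module. By Lemma \ref{split}(1) and induction on the projective dimension of $M$, each $\Ext^i_B(Y,M)$ is a finitely generated graded $Y$-module. The module $Y$ has a finite resolution by finite sums of shifts of modules $fB$, with $f\in H$ idempotent. Hence
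$$\chi(M):=\sum_i(-1)^ih_{\Ext^i_B(Y,M)}=\sum_fc_f(z)\,h_{Mf}$$
for finitely many Laurent polynomials $c_f$ which do not depend on $M$.

By Lemma \ref{local}, the modules $\Ext^i_B(Y,Y)$ for $i\geq1$ and $\Ext^i_B(Y,Y')$ for $i\geq2$ are zero or have dimension less than $s$. Also $\Hom_B(Y,Y)=Y$, while $\Hom_B(Y,Y')=0$ because $P\not\subseteq\mu(P)$. Therefore $\lim(1-z)^s\chi(Y)>0$ and $\lim(1-z)^s\chi(Y')\leq0$. The lemma follows.
\end{proof}

\begin{thm}\label{max}
If the homological determinant is trivial, then $R\#H$ and $R^H$ are maximal orders. In particular, taking $H=\kk$, every noetherian AS regular algebra is a maximal order.
\end{thm}
\begin{proof}
By Lemma \ref{Nak}, $\mu$ restricts to an inner automorphism of $H$. Let $P$ be a graded ideal and $f\in H$ an idempotent. Then $(B/\mu(P))f\cong(B/P)\mu^{-1}(f)\cong(B/P)f$ as graded vector spaces. So there is no prime as in Lemma \ref{Euler}. Apply Proposition \ref{stable} and Lemma \ref{corner}.
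\end{proof}

\subsection{Quasi-reflections}

Let $G$ be a finite group of graded automorphisms of $R$, let $H=\kk G$, and put $n=\GKdim R$. Assume that $\kk$ has characteristic zero and contains the $|G|$-th roots of unity.

The \emph{trace} of $g\in G$ is $\Tr_R(g)=\sum_i\mathrm{tr}(g|_{R_i})z^i$. For a finitely generated graded $B$-module $M$, let $\tau_M(g)$ be the corresponding series for right multiplication by $g$. A finite projective resolution of $M$ shows, as in \cite{JZ}, that
\begin{equation}\label{trace}
\tau_M(g)\in\kk[z^{\pm1}]\,\Tr_R(g^{-1}).
\end{equation}
Taking $M=\kk$ shows that all these series are rational. An element $g\neq1$ is a \emph{quasi-reflection} if $\Tr_R(g)$ has a pole of order $n-1$ at $z=1$.

The algebra $R$ is \emph{CM} if $j_R(M)+\GKdim M=n$ for all nonzero finitely generated $M$. In that case, a nonzero ideal $I$ of $B$ satisfies $I^*\neq B$ if and only if $\GKdim B/I=n-1$.

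Call a finitely generated graded $B$-module $M$ \emph{torsion} if $\GKdim M\leq n-1$, and then put $m(M)=\lim(1-z)^{n-1}h_M$. This function is additive, and its values are nonnegative integer multiples of $\lim(1-z)^nh_R$. Call a torsion module $T$ \emph{critical} if $m(T)>0$ and $m(T/T')=0$ for all nonzero graded submodules $T'$. A nonzero homogeneous map between critical modules is injective. By induction on $m$, every torsion module has a finite filtration whose factors are cyclic critical or have $m=0$.

\begin{lem}\label{large}
Let $M$ be torsion and $T$ critical, and suppose that
$$\limsup\,(1-z)^{n-1}h_{\Hom_B(M,T)}>0.$$
Then some nonzero graded submodule of $T$ has nonzero annihilator.
\end{lem}
\begin{proof}
Filtering $M$ and using left exactness, we may assume that $M=B/L$ is critical. Put $V=\Hom_B(M,T)=\{v\in T\mid vL=0\}$. Each nonzero homogeneous $v\in V$ has annihilator exactly $L$. In particular a shift of $M$ embeds in $T$, so it suffices to show that $M$ is not faithful.

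Suppose that it is. We construct homogeneous $b_i,x_i\in B$ with $b_ix_k\in L$ for $i<k$ and $b_kx_k\notin L$. Given $b_1,\dots,b_{k-1}$, the map $B\to M^{k-1}$, $x\mapsto(b_ix+L)_i$, is not injective, since $M$ is torsion. Take a nonzero homogeneous $x_k$ in its kernel, and use faithfulness to find $b_k$.

If $\sum_{i\leq k}v_ib_i=0$ with homogeneous $v_i\in V$, then multiplying by $x_k,x_{k-1},\dots$ in turn shows that all $v_i$ vanish. So $(\sum_{i\leq k}z^{\deg b_i})h_V\leq h_T$ coefficientwise. Thus $k\limsup(1-z)^{n-1}h_V\leq m(T)$ for all $k$, a contradiction.
\end{proof}

\begin{thm}\label{refl}
Suppose that $R$ is CM. Then the following are equivalent.
\begin{enumerate}
\item $G$ contains no quasi-reflection.
\item $R\#G$ is a maximal order.
\item $\varphi$ is bijective and $R^G$ is a maximal order.
\end{enumerate}
\end{thm}
\begin{proof}
Conditions (2) and (3) are equivalent by Lemma \ref{corner}.

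Fix $g\neq1$ in $G$. Choose a nonzero homogeneous $a\in R$, of degree $l$, with $g(a)=\zeta a$ and $\zeta\neq1$. By Theorem \ref{domain}, $a$ is regular in $B$. Let $f_\lambda$ be the primitive idempotents of $\kk\langle g\rangle$, where $gf_\lambda=\lambda f_\lambda$. Then $f_{\zeta\lambda}a=af_\lambda$. For torsion $M$, put $m_\lambda(M)=\lim(1-z)^{n-1}h_{Mf_\lambda}$. The series $\tau_M(g)=\sum_\lambda\lambda h_{Mf_\lambda}$ has pole order at most $n-1$, and its coefficient of $(1-z)^{1-n}$ is $\sum_\lambda\lambda m_\lambda(M)$. Computing the trace of $x\mapsto g^{-1}xg$ on $B/aB$ in two ways, we get
\begin{equation}\label{conj}
(1-\zeta^{-1}z^l)\,|C_G(g)|\,\Tr_R(g^{-1})=\sum_\lambda\lambda^{-1}\tau_{f_\lambda(B/aB)}(g),
\end{equation}
where $C_G(g)$ is the centralizer of $g$. The modules $f_\lambda(B/aB)$ are torsion, so $\Tr_R(g^{-1})$ has pole order at most $n-1$.

(1) $\Rightarrow$ (2). By (1), \eqref{conj} and \eqref{trace}, the function $(1-z)^{n-1}\tau_M(g)$ vanishes at $z=1$ for all $M$ and all $g\neq1$. So for torsion $M$ and an idempotent $f=\sum_g\alpha_gg$, we have $\lim(1-z)^{n-1}h_{Mf}=\alpha_1m(M)$. A prime as in Lemma \ref{Euler} would have $s=n-1$, because $R$ is CM. Since $h_Y=h_{Y'}$, this would contradict that lemma. So $B$ is a maximal order by Proposition \ref{stable}.

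(2) $\Rightarrow$ (1). It suffices to prove that $m_\lambda(T)=m_{\zeta\lambda}(T)$ for all $\lambda$ and all critical $T$. Indeed, then $\sum_\lambda\lambda m_\lambda(M)=0$ for all torsion $M$, and \eqref{conj} shows that $g^{-1}$ is not a quasi-reflection.

Suppose that this fails for $T$. As $\zeta$ has finite order, $m_{\zeta\lambda}(T)>m_\lambda(T)$ for some $\lambda$. Right multiplication by $a$ maps $Tf_{\zeta\lambda}$ to $Tf_\lambda$, and its kernel on $T$ is $\Hom_B(B/aB,T)$. So Lemma \ref{large} applies with $M=B/aB$. Passing to a nonzero graded submodule of $T$ does not change the numbers $m_\lambda(T)$. Choosing one with maximal nonzero annihilator, we may assume that the annihilator of $T$ is a nonzero graded prime $P$. Then $\GKdim B/P=n-1$, so $P^*\neq B$. By Proposition \ref{stable}, $\mu(P)=P$, and so $PP^*\subseteq B$.

Choose a nonzero graded right ideal $W$ of $B/P$ with $m(W)$ minimal. It is critical. Any critical $B/P$-module is faithful over $B/P$, so it receives a nonzero homogeneous map from $W$ and has the same numbers $m_\lambda$ as $W$. It follows that
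$$m_\lambda(B/P^k)=c_k\,m_\lambda(T),\qquad\text{where } c_k=m(B/P^k)/m(T).$$

We claim that $c_k\to\infty$. Otherwise $m(P^k/P^{k+1})=0$ for some $k$. Let $\fb\supseteq P$ be the right annihilator of this bimodule. As the bimodule is finitely generated on the left, $B/\fb$ embeds in a finite sum of its shifts. So $m(B/\fb)=0$, and $\fb^*=B$. Now $P^k\fb P^*\subseteq P^{k+1}P^*\subseteq P^k$, whence $\fb P^*\subseteq O_r(P^k)=B$. Thus $P^*\subseteq\mu^{-1}(\fb^*)=B$. This contradiction proves the claim.

The cokernel of right multiplication by $a$ from $(B/P^k)f_{\zeta\lambda}$ to $(B/P^k)f_\lambda$ is a graded subquotient of $B/Ba$. Therefore, for all $k$ and $\lambda$,
$$c_k\big(m_\lambda(T)-m_{\zeta\lambda}(T)\big)\leq\lim(1-z)^{n-1}(1-z^l)h_B<\infty .$$
Hence $m_\lambda(T)\leq m_{\zeta\lambda}(T)$ for all $\lambda$. Summing over $\lambda$ forces equality, contrary to the choice of $T$.
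\end{proof}

Our last result is \cite[Conjecture 1.3]{LZ}. The Koszul case is \cite[Lemma 3.10]{LZ}.

\begin{cor}
Let $R$ be a noetherian AS regular CM algebra over any field of characteristic zero. A finite group $G$ of graded automorphisms of $R$ with trivial homological determinant contains no quasi-reflection.
\end{cor}
\begin{proof}
A finite extension of the base field preserves the hypotheses and the traces, so we may assume that $\kk$ contains the $|G|$-th roots of unity. Then $R\#G$ is a maximal order by Theorem \ref{max}, and Theorem \ref{refl} applies.
\end{proof}

\end{document}
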